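# The sharp density Frankl–Rödl theorem on the sphere, and the chromatic number of Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every linearly independent configuration of $k$ unit vectors, we determine the optimal exponential lower bound on the probability that a random congruent copy lies in $A_1\times\dots\times A_k$, where the sets $A_i\subseteq S^{n-1}$ have prescribed exponentially small measures. We also prove a sharp Brunn–Minkowski inequality for sets avoiding distance 1. It gives $\chi(\mathbb R^n)\ge(1+\sqrt2-o(1))^n$. The best previous lower bound was $(2+o(1))^n$, and the best upper bound is $(2.598\ldots+o(1))^n$.

## 1. Results

### 1.1 Configurations on the sphere

Let $\sigma$ be the uniform probability measure on $S^{n-1}$. Subsets of spheres are Borel. Let $\mathcal C_k$ be the set of positive semidefinite $k\times k$ matrices with unit diagonal, with the maximum-entry norm $\|\cdot\|_\infty$. For positive definite $R\in\mathcal C_k$, let $P_R(A_1,\dots,A_k)$ be the probability that a uniformly random $k$-tuple with Gram matrix $R$ lies in $A_1\times\dots\times A_k$.

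**Previous results.** Guruswami and Li [GL] proved $P_R(A,\dots,A)\ge c\,\sigma(A)^C$ for a class of "inductive" matrices $R$, provided $\sigma(A)\ge n^{-\varepsilon}$. For orthogonal pairs, Klartag and Regev [KR] reach $\sigma(A)\ge e^{-cn^{1/3}}$. Guruswami and Li posed three problems:

- obtain bounds for exponentially small sets;
- treat arbitrary triangles;
- prove a density version of the Matoušek–Rödl theorem [MR] on simplices of circumradius less than 1. On the unit sphere, these are the configurations with $R$ positive definite.

Exponential bounds for sets containing no copy of a configuration are known, without matching constructions [FR1, FR2, COSV]. For the existence of one orthogonal pair, Ibiapina et al. [I] recently found the sharp threshold, proving Kalai's double cap conjecture.

We determine the sharp exponent of the count for all these configurations. Write $\det_+M=\det M$ if $M\succeq0$, and $\det_+M=0$ otherwise. For $a\in(0,1)^k$ put
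$$\Phi(R,a)=\min\Big\{\Big(\frac{\det_+(R-W)}{\det R}\Big)^{1/2}:\ W\succeq0,\ W_{ii}=1-a_i^2\Big\}.$$

**Theorem 1.** For every positive definite $R\in\mathcal C_k$ and every $a\in(0,1)^k$,
$$\lim_{n\to\infty}\ \inf\big\{P_R(A_1,\dots,A_k)^{1/n}:\ \sigma(A_i)\ge a_i^n\text{ for all }i\big\}=\Phi(R,a).$$

**Corollary 2.**

(a) For pairs with inner product $r$ and $a_1=a_2=a$, we have $\Phi^2=\big(1-\frac{2(1-a^2)}{1-|r|}\big)_+$.

(b) For $k$ mutually orthogonal vectors, $\Phi^2=\big(1-\sum_i(1-a_i^2)\big)_+$.

(c) Suppose $R_{ij}\le0$ for $i\ne j$, and let $\varrho$ be the circumradius of the configuration. The supremum of the measures of sets containing no copy of it is $(\varrho+o(1))^n$. For $k$ mutually orthogonal vectors this is $(\sqrt{1-1/k}+o(1))^n$.

The key step shows that exact and approximate copies are equally abundant on the exponential scale, uniformly over all sets.

**Theorem 3.** For every positive definite $R\in\mathcal C_k$ and $\varepsilon>0$ there are $\delta>0$ and $n_0$ such that
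$$\big|P_{R'}(A_1,\dots,A_k)^{1/n}-P_R(A_1,\dots,A_k)^{1/n}\big|\le\varepsilon$$
for all $n\ge n_0$, all $A_i\subseteq S^{n-1}$, and all $R'\in\mathcal C_k$ with $\|R'-R\|_\infty\le\delta$.

### 1.2 Unit distances in $\mathbb R^n$

A principal motivation for spherical avoidance problems is the chromatic number $\chi(\mathbb R^n)$ of the unit-distance graph. Let $m_1(\mathbb R^n)$ be the supremum of the upper densities of measurable sets with no two points at distance 1.

**Previous results.** Frankl and Wilson [FW] proved that $\chi(\mathbb R^n)$ grows exponentially. Raigorodskii [R] obtained the base $1.239$, and Bachoc, Passuello and Thiery [BPT] proved $m_1\le(1.268+o(1))^{-n}$. The current record, due to Davies [D1], is $m_1\le(2+o(1))^{-n}$ and $\chi\ge(2+o(1))^n$. In the other direction, Hoffman [H] improved the Larman–Rogers base $3$ to $3\sqrt3/2=2.598\ldots$; see [D2] for the corresponding bounds on both $\chi$ and $m_1$.

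Let $B_L$ be the closed ball of radius $L$ about the origin.

**Theorem 4.** Let $0<L\le1/\sqrt2$ and $1<\lambda<1+2L$. For all large $n$, every compact $A\subset\mathbb R^n$ with no two points at distance 1 satisfies
$$\operatorname{vol}(A+B_L)\ge\lambda^n\operatorname{vol}(A).$$

The constant $1+2L$ is optimal, as balls of diameter just below 1 show.

**Corollary 5.** $m_1(\mathbb R^n)\le(1+\sqrt2-o(1))^{-n}$, and $\chi(\mathbb R^n)\ge(1+\sqrt2-o(1))^n$.

*Proof.* Take $L=1/\sqrt2$. By inner regularity, a measurable set avoiding distance 1 meets a cube $Q$ in volume at most $\lambda^{-n}\operatorname{vol}(Q+B_L)$. Letting $Q$ grow gives the first claim. The second follows from Davies's theorem [D1] that $\chi(\mathbb R^n)\ge1/m_1(\mathbb R^n)$ for $n\ge4$. ∎

For measurable colourings, [D1] is not needed. The exact growth rate of $\chi(\mathbb R^n)$ remains open, now between $2.414\ldots$ and $2.598\ldots$. Section 4, which proves Theorem 4, is independent of Sections 2 and 3.

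## 2. Proof of Theorem 3

The argument is an analytic relative of the coordinate-by-coordinate deformation of Frankl and Rödl [FR1].

On $S^2$, let $T_tg(x)$ be the average of $g$ over $\{y:x\cdot y=t\}$. The eigenvalues of $T_t$ are the Legendre polynomials evaluated at $t$. They tend to zero uniformly on compact subsets of $(-1,1)$. This compactness is also used in [DP].

**Lemma 6.** Fix a compact interval $\mathcal J\subset(-1,1)$, $p>1$ and $0<\beta\le1/4$. There is $\delta_0>0$ such that, for $t,t'\in\mathcal J$ with $|t-t'|\le\delta_0$ and all bounded $f,g\ge0$ on $S^2$,
$$\langle f,T_tg\rangle\le2\langle f,T_{t'}g\rangle+\beta\langle f,(T_tg^p)^{1/p}\rangle+\beta\langle(T_tf^p)^{1/p},g\rangle .$$

*Proof.* Fix $\theta\in(1/p,1)$. By Markov's inequality, every random variable $U\ge0$ satisfies $\int_0^\infty\Pr(U>u)^\theta du\le C\|U\|_p$, where $C=p\theta/(p\theta-1)$. Put $\beta'=\beta/C$. By integrating over the level sets of $f$ and $g$, it suffices to prove, for sets $A,B$, that
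$$e:=\langle1_A,T_t1_B\rangle\le2\langle1_A,T_{t'}1_B\rangle+\beta'S,\qquad S:=\int_A(T_t1_B)^\theta+\int_B(T_t1_A)^\theta .$$

We may assume $e>\beta'S$. Define $\kappa$ by $\kappa^{1-\theta}=\beta'/2$, and let
$$A'=A\cap\{T_t1_B>\kappa\},\qquad B'=B\cap\{T_t1_A>\kappa\}.$$
Both sets have measure at most $e/\kappa$. Pairs outside $A'\times B'$ contribute at most $\kappa^{1-\theta}S<e/2$ to $e$.

By truncating the harmonic expansion, write $T_t$ as an operator with kernel bounded by $M=M(\mathcal J,\kappa)$ plus an operator of $L^2$ norm at most $\kappa/4$. Then
$$e/2\le\langle1_{A'},T_t1_{B'}\rangle\le Me^2/\kappa^2+e/4,$$
so $e\ge\kappa^2/(4M)$.

The eigenvalue decay also makes $t\mapsto T_t$ uniformly continuous in operator norm on $\mathcal J$. Choose $\delta_0$ so that $\|T_t-T_{t'}\|\le\kappa^2/(8M)$. Then $\langle1_A,T_{t'}1_B\rangle\ge e/2$. ∎

Now let $(t_b,t'_b)$, $b\in[N]$, be pairs as in Lemma 6. For $I\subseteq[N]$, let $\mathbb E_I$ denote expectation over independent uniformly random pairs $(x_b,y_b)$ on $S^2$, with inner product $t'_b$ for $b\in I$ and $t_b$ otherwise.

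**Lemma 7.** For $f,g:(S^2)^N\to[0,1]$ and every integer $j\ge0$,
$$\mathbb E_\emptyset[f(x)g(y)]\le2^j\sum_{|I|=j}\big(\mathbb E_I[f(x)^pg(y)^p]\big)^{1/p}+(4\beta)^N\beta^{-j}.$$

*Proof.* The case $j=0$ is Jensen's inequality, and the case $N=0$ is trivial. Otherwise we induct on $N$. Apply Lemma 6 in the first coordinate with the others fixed, and average. This gives three terms.

In the first term, fix $(x_1,y_1)$ and use the case $(N-1,j-1)$. Jensen's inequality moves the average over $(x_1,y_1)$ inside the $p$-th roots. We obtain the summands with $1\in I$, each with coefficient $2^j$, and the error $2(4\beta)^{N-1}\beta^{1-j}$.

In the second term, fix $x_1$ and apply the case $(N-1,j)$ to
$$f(x_1,\cdot)\quad\text{and}\quad\big(\mathbb E_\emptyset[g(y_1,\cdot)^p\mid x_1]\big)^{1/p}.$$
Jensen's inequality gives the summands with $1\notin I$, each with coefficient $\beta2^j$, and the error $(4\beta)^{N-1}\beta^{1-j}$. The third term is symmetric.

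Since $2\beta\le1$ and the errors sum to $(4\beta)^N\beta^{-j}$, the lemma follows. ∎

### Pairs

We prove Theorem 3 for $k=2$, uniformly for inner products $r,r'\in[-r_0,r_0]$, where $r_0<1$. Write $P_r$ for $P_R(A_1,A_2)$, and let $0<\varepsilon<1$.

Scale the sphere to radius $\sqrt n$. Split the coordinates into blocks $1,\dots,N$ of size 3 and a block $0$ of size $d\in\{3,4,5\}$. Let $Q_b$ be the $2\times2$ Gram matrix of the random pair $(x,y)$ on block $b$, so that $\sum_{b=0}^N Q_b=nR$.

The pair is distributed as two independent standard Gaussian vectors conditioned on their Gram matrix. By the Wishart formula, $(Q_1,\dots,Q_N)$ has Lebesgue density
$$c_n(1-r^2)^{-(n-3)/2}(\det Q_0)^{(d-3)/2}\quad\text{on }\{Q_0,\dots,Q_N\succ0\}.\tag{1}$$
Given $Q=(Q_0,\dots,Q_N)$, the blocks are independent and rotation invariant. Let $\Pi(Q)$ be the conditional probability of $A_1\times A_2$.

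Call a block $b\ge1$ *good* if both eigenvalues of $Q_b$ lie in $[\kappa,48]$. We claim that, for some $\kappa=\kappa(\varepsilon,r_0)>0$ and all large $n$, there are at least $n/6$ good blocks with probability at least $1-\varepsilon^n$.

The total trace is $2n$, so at most $n/24$ blocks violate the upper bound. For the lower bound, write $(x,y)=\Gamma(\Gamma^T\Gamma)^{-1/2}(nR)^{1/2}$, where $\Gamma$ is a standard Gaussian $n\times2$ matrix. Then
$$\lambda_{\min}(Q_b)\ge\lambda_{\min}(\Gamma_b^T\Gamma_b)\,\frac{n(1-r_0)}{\operatorname{tr}\Gamma^T\Gamma}.$$
Choose $K$ with $\Pr(\operatorname{tr}\Gamma^T\Gamma>Kn)\le\varepsilon^n/2$. Then choose $\kappa$ so small that $u=\Pr\big(\lambda_{\min}(\Gamma_b^T\Gamma_b)<\kappa K/(1-r_0)\big)$ satisfies $2^nu^{n/12}\le\varepsilon^n/2$. The $\Gamma_b$ are independent. So, except with probability $\varepsilon^n$, at most $n/12$ blocks violate the lower bound. This proves the claim.

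Now choose:

- $p>1$ such that $u^{1/p}\le u+\varepsilon$ for all $u\in[0,1]$;
- $\gamma\in(0,1/13)$ such that $j=\lceil\gamma n\rceil$ satisfies $2^j\binom Nj\le(1+\varepsilon)^n$ for large $n$;
- $\beta\in(0,1/4]$ such that $(4\beta)^{1/6}\beta^{-1/12}\le\varepsilon$.

Let $Q^I$ be obtained from $Q$ by adding $(r'-r)n/j$ to the off-diagonal entries of $Q_b$ for each $b\in I$. The cosines of the angles in good blocks lie in a fixed compact subinterval of $(-1,1)$, and this operation changes them by at most $|r'-r|/(\gamma\kappa)$.

For small $|r'-r|$ we may therefore apply Lemma 7 to the good blocks, and average over the other blocks by Jensen's inequality. When there are at least $n/6$ good blocks, this gives
$$\Pi(Q)\le2^j\sum_{|I|=j,\ I\text{ good}}\Pi(Q^I)^{1/p}+\varepsilon^n.$$

The map $Q\mapsto Q^I$ is a translation that fixes $Q_0$ and replaces $r$ by $r'$. For small $|r'-r|$, it changes the density (1) by a factor of at most $(1+\varepsilon)^n$. Integrating and using Jensen's inequality again,
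$$P_r\le(1+\varepsilon)^{2n}P_{r'}^{1/p}+2\varepsilon^n .$$
Hence $P_r^{1/n}\le P_{r'}^{1/n}+O(\varepsilon)$. The roles of $r$ and $r'$ are symmetric.

### General $k$

We change one entry at a time. Suppose that $R,R'$ lie in a fixed compact set of positive definite matrices and differ only in the inner product of $x_1$ and $x_2$.

Condition on $x_3,\dots,x_k$. The projections of $x_1,x_2$ onto their span are then determined, and are the same for $R$ and $R'$. The normalized orthogonal components form a uniformly random pair in dimension $n'=n-k+2$, with inner product $r$ or $r'$ respectively. These numbers stay in a compact subinterval of $(-1,1)$, and $|r-r'|=O(\|R-R'\|_\infty)$.

By the case of pairs, the two conditional probabilities $U,U'$ satisfy $|U^{1/n'}-U'^{1/n'}|\le\varepsilon$. Minkowski's inequality in $L^{n'}$ gives $|P_R^{1/n'}-P_{R'}^{1/n'}|\le\varepsilon$. Finally, $u^{1/n}-u^{1/n'}\to0$ uniformly on $[0,1]$. ∎

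## 3. Proof of Theorem 1

By Theorem 3 it is enough to count approximate copies. We write a point of $A_i$ as a multiple of a uniformly random vector plus a remainder. A Ramsey argument makes the Gram matrix of the remainders depend continuously on the Gram matrix of the uniform vectors. Brouwer's theorem then produces the prescribed total $R$.

### 3.1 Two lemmas

**Lemma 8.** Let $0<b<a<1$ and $\eta>0$. If $n$ is large and $\sigma(A)\ge a^n$, there is a coupling of $X$, uniform on $A$, and $G$, uniform on $S^{n-1}$, with $\Pr(|X\cdot G-b|>\eta)\le\eta$.

*Proof.* By Strassen's marriage theorem [S], it suffices to show the following for each closed $E$ with $\sigma(E)\ge\eta a^n$: with probability at least $1-\eta$, some $x\in E$ has $|x\cdot G-b|\le\eta$.

Let $x(g)\in E$ maximize $x\cdot g$. The function $h(g)=x(g)\cdot g$ is 1-Lipschitz, so it is concentrated at its median $h_0$. A cap of measure $\sigma(E)$ has angular radius at least $\arcsin a-o(1)$. Spherical isoperimetry therefore gives $h_0\ge a-o(1)>b$.

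Take a uniformly random pair $(G',G)$ with inner product $b/h_0$. Then, in probability,
$$x(G')\cdot G=(b/h_0)h(G')+o(1)=b+o(1).\qquad\blacksquare$$

For $c\in\mathbb R^q$ and $S=\{s_1<\dots<s_q\}$, write $c_S=\sum_jc_je_{s_j}$. We use the *spread vector lemma* of Matoušek and Rödl ([MR]; see also [FR2]):

> For all $k$ and $\eta>0$ there are a unit vector $c$ in some $\mathbb R^q$ and a $k$-dimensional subspace of some $\mathbb R^s$, every unit vector of which is within $\eta$ of some $c_S$.

In particular, every matrix in $\mathcal C_k$ is within $2\eta$ of the Gram matrix of some $c_{S_1},\dots,c_{S_k}$.

**Lemma 9.** For all $k$ and $\eta>0$ there is a finite set $\Omega$ of unit vectors with the following property. Let $v_1,\dots,v_k$ be arbitrary maps from $\Omega$ to the unit sphere of a real Hilbert space. Then there is a continuous $H:\mathcal C_k\to\mathcal C_k$ such that, for each $C\in\mathcal C_k$, some $\alpha_1,\dots,\alpha_k\in\Omega$ satisfy
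$$\|\operatorname{Gram}(\alpha_i)-C\|_\infty\le\eta,\qquad\|\operatorname{Gram}(v_i(\alpha_i))-H(C)\|_\infty\le\eta .$$

*Proof.* **Setup.** Choose $C^1,\dots,C^N\in\mathcal C_k$ and a continuous partition of unity $(\theta_l)$ on $\mathcal C_k$ such that $\|\sum_l\theta_l(C)C^l-C\|_\infty\le\eta/4$. Choose a unit vector $c\in\mathbb R^q$ and, for each $l$, a $k$-tuple of $q$-sets whose spread vectors have Gram matrix within $\eta/4$ of $C^l$. Call this tuple *pattern $l$*.

Put $\kappa=\eta/(8N)$, and take $m$ with $(N+k/\kappa^2)/m\le\eta/2$. Split each $qm$-set $S$ into consecutive $q$-sets $S_1<\dots<S_m$, and put $\alpha(S)=m^{-1/2}\sum_bc_{S_b}$. We claim that $\Omega_L=\{\alpha(S):S\subseteq[L]\}$ works for some $L$.

**A homogeneous limit.** Suppose that each $\Omega_L$ has a counterexample $(v_i^L)$. By Ramsey's theorem, $[L]$ has a subset, of size tending to infinity, on which $v_i^L(\alpha(S))\cdot v_j^L(\alpha(S'))$ depends up to $o(1)$ only on $i$, $j$ and the order type of $(S,S')$. Pass to a subsequence along which these finitely many values converge.

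The limits define a positive semidefinite kernel. So there are unit vectors $w_i(S)$ in a Hilbert space, indexed by the $qm$-subsets of $\mathbb Q$, with exactly these inner products. Any $k$-tuple of such subsets embeds, preserving order, into the Ramsey subset for large $L$. For a contradiction, it therefore suffices to prove the conclusion for the $w_i$, with $\eta/2$ in the second inequality.

**Removing influential blocks.** From now on require $S_b\subset\mathbb Q\cap(b,b+1)$. Let $\mathcal G_b$ be the group of order automorphisms of this rational interval. The product $\prod_b\mathcal G_b$ acts transitively on our sets $S$, and orthogonally on the closed span of the $w_i(S)$.

For $I\subseteq[m]$, let $\pi_I$ be the orthogonal projection onto the vectors fixed by $\mathcal G_I=\prod_{b\in I}\mathcal G_b$. It commutes with the action. So $\mathcal E(I)=\sum_i\|\pi_Iw_i(S)\|^2\in[0,k]$ does not depend on $S$.

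Adding elements greedily, we find $I$ with $|I|\le k/\kappa^2$ and $\mathcal E(I)-\mathcal E(I\cup\{b\})\le\kappa^2$ for every $b$. Put $u_i(S)=\pi_Iw_i(S)$. This vector is within $\kappa$ of $\pi_{I\cup\{b\}}w_i(S)$, which does not depend on $S_b$. Hence
$$\text{changing one block of }S\text{ moves }u_i(S)\text{ by at most }2\kappa.\tag2$$
Moreover,
$$w_i(S)\cdot w_j(S')=u_i(S)\cdot u_j(S')\quad\text{if }S_b<S'_b\text{ for all }b\in I.\tag3$$

To prove (3), recall that $\pi_Iw$ is the point of least norm in the closed convex hull of the orbit $\mathcal G_Iw$. Approximate $u_i(S)$ and $u_j(S')$ by finite convex combinations $x$ and $y$ of the respective orbits. Choose $g\in\mathcal G_I$ that, for each $b\in I$, moves all $b$-th blocks occurring in $y$ to the right of those occurring in $x$. Then $gy$ approximates $u_j(S')$ equally well, and $x\cdot gy=w_i(S)\cdot w_j(S')$. This gives (3).

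**Constructing $H$.** For $C\in\mathcal C_k$, define sets $S^1(C),\dots,S^k(C)$ block by block.

- In a block $b\in I$, use fixed sets $S^1_b<\dots<S^k_b$.
- In a block $b\notin I$, use a fixed order-isomorphic copy of pattern $l$, where $l$ is least with $\theta_1(C)+\dots+\theta_l(C)\ge b/m$.

The Gram matrix of the $\alpha(S^i(C))$ is within $\eta/2+(N+|I|)/m\le\eta$ of $C$.

Let $H_0(C)\in\mathcal C_k$ be the Gram matrix of the $w_i(S^i(C))$. If $\|C-C'\|_\infty$ is small enough, the two constructions differ in at most $N$ blocks. By (2) and (3), we then have $\|H_0(C)-H_0(C')\|_\infty\le4N\kappa=\eta/2$. Averaging values of $H_0$ with a fine partition of unity gives a continuous $H:\mathcal C_k\to\mathcal C_k$ within $\eta/2$ of $H_0$. ∎

### 3.2 The lower bound

Let $\sigma(A_i)\ge a_i^n$, and fix $0<b_i<a_i$. Put $\tau_i=\sqrt{1-b_i^2}$, and let $D_b,D_\tau$ be the corresponding diagonal matrices. The matrices $W$ in the definition of $\Phi(R,b)$ are exactly $D_\tau HD_\tau$ with $H\in\mathcal C_k$. Thus $\Phi(R,\cdot)$ is continuous, and it suffices to prove $\liminf P_R^{1/n}\ge\Phi(R,b)$.

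We may assume $\Phi(R,b)>0$. Put
$$\Delta=\Phi(R,b)^2\det R\Big/\prod_ib_i^2>0.$$
Fix $\varepsilon>0$. Take $\eta$ small, in particular with $3\eta\le\delta$ for the $\delta$ of Theorem 3. Let $\Omega\subset\mathbb R^L$ come from Lemma 9. By Lemma 8 there are Markov kernels $K_i$ that take a uniform $G$ to a uniform $X\in A_i$, with $X\cdot G\to b_i$ in probability.

Let $\Gamma$ be a standard Gaussian $n\times L$ matrix, and put $G_\alpha=\Gamma\alpha/|\Gamma\alpha|$. Given $\Gamma$, sample $X_{i,\alpha}\sim K_i(G_\alpha,\cdot)$ independently for $i\in[k]$ and $\alpha\in\Omega$. The Gaussian vector $\Gamma\alpha'-(\alpha\cdot\alpha')\Gamma\alpha$ is independent of $(\Gamma\alpha,X_{i,\alpha})$. So, in probability,
$$G_\alpha\cdot G_{\alpha'}\to\alpha\cdot\alpha',\qquad X_{i,\alpha}\cdot G_{\alpha'}\to b_i\,\alpha\cdot\alpha'.$$
Let $v_i(\alpha)$ be the unit vector in the direction of $X_{i,\alpha}-b_iG_\alpha$. With probability $1-o(1)$, for all indices simultaneously,
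$$X_{i,\alpha}\cdot X_{j,\alpha'}=b_ib_j\,\alpha\cdot\alpha'+\tau_i\tau_j\,v_i(\alpha)\cdot v_j(\alpha')+o(1).\tag4$$

Apply Lemma 9 to these $v_i$. By the definition of $\Phi$, the continuous map
$$C\longmapsto D_b^{-1}\big(R-D_\tau H(C)D_\tau\big)D_b^{-1}$$
sends $\mathcal C_k$ to matrices in $\mathcal C_k$ of determinant at least $\Delta$. By Brouwer's theorem it has a fixed point. By (4), with probability $1-o(1)$ some tuple $(\alpha_i)\in\Omega^k$ satisfies
$$\det\operatorname{Gram}(\alpha_i)\ge\Delta-O(\eta)>0,\qquad\|\operatorname{Gram}(X_{i,\alpha_i})-R\|_\infty\le3\eta .$$
Hence one deterministic tuple does so with probability at least $\frac12|\Omega|^{-k}$. Let $C_0$ be its Gram matrix, which ranges over a finite set independent of $n$.

Compare $(\Gamma\alpha_1,\dots,\Gamma\alpha_k)$ with $k$ independent standard Gaussian vectors. The log-likelihood ratio is a sum of $n$ i.i.d. terms of mean $-\frac12\log\det C_0$. By the law of large numbers, the event $\|\operatorname{Gram}(X_{i,\alpha_i})-R\|_\infty\le3\eta$ has probability at least $e^{-o(n)}(\det C_0)^{n/2}$ when independent vectors are fed into the kernels.

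In that experiment the outputs are independent and uniform on the $A_i$. Therefore
$$\sigma^{\otimes k}\Big\{x\in\prod_i A_i:\|\operatorname{Gram}(x)-R\|_\infty\le3\eta\Big\}\ge e^{-o(n)}(\Delta-O(\eta))^{n/2}\prod_ia_i^n .$$

Under $\sigma^{\otimes k}$, the Gram matrix has density $n^{O(1)}(\det R')^{(n-k-1)/2}$ at $R'$. By Theorem 3, the left side is at most
$$n^{O(1)}(\det R+O(\eta))^{n/2}\big(P_R^{1/n}+\varepsilon\big)^n.$$
Take $n$-th roots, and let $n\to\infty$, then $\eta\to0$, then $\varepsilon\to0$. We obtain
$$\liminf_n P_R^{1/n}\ge(\Delta/\det R)^{1/2}\prod_i a_i\ge\Phi(R,b).$$

### 3.3 Sharpness

Write a minimizing $W$ as the Gram matrix of $w_1,\dots,w_k\in\mathbb R^k$. Let $\bar x$ denote the first $k$ coordinates of $x$, and put $A_i=\{x:|\bar x-w_i|<\eta\}$. Then
$$\lim_n\sigma(A_i)^{1/n}=\sup_{|u-w_i|<\eta}(1-|u|^2)_+^{1/2}>a_i.$$

For a random tuple with Gram matrix $R$, the matrix $U=(\bar x_1,\dots,\bar x_k)$ is a $k\times k$ corner of a Haar orthogonal matrix, multiplied by $R^{1/2}$. Its density is therefore
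$$n^{O(1)}\big(\det{}_+(R-U^TU)/\det R\big)^{(n-2k-1)/2}.$$
As $\eta\to0$, the resulting upper bound on $\limsup P_R^{1/n}$ tends to $\Phi(R,a)$. This proves Theorem 1. ∎

### 3.4 Proof of Corollary 2

For (a), minimize $a^4-(r-w)^2$ over $|w|\le1-a^2$. For (b), use $\det_+(I-W)\ge(1-\operatorname{tr}W)_+$, with equality when $W$ has rank one.

For (c), take all $a_i=a$. Every admissible $W$ satisfies
$$z^TWz\le(1-a^2)\max_{s\in\{\pm1\}^k}(s\cdot z)^2.$$
Hence $\Phi>0$ whenever $(1-a^2)s^TR^{-1}s<1$ for all sign vectors $s$.

A positive definite matrix with nonpositive off-diagonal entries has an entrywise nonnegative inverse. So $s^TR^{-1}s$ is largest at $s=\mathbf 1$, where it equals $1/(1-\varrho^2)$. Thus $\Phi>0$ for $a>\varrho$.

Conversely, the vector $t$ of first coordinates of a copy satisfies $t^TR^{-1}t\le1$. So the cap $\{x:x\cdot e_1>\sqrt{1-\varrho^2}\}$, of measure $(\varrho+o(1))^n$, contains no copy. ∎

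**Remark (constant density).** The second and third problems above also concern sets of constant measure, where one wants a constant lower bound. If $\mu$ is the least eigenvalue of $R$, then
$$P_R(A_1,\dots,A_k)\ge\prod_i\sigma(A_i)^{1/\mu}-o(1).$$
Indeed, centred Gaussian vectors $g_i$ with covariance $R\otimes I_n$ satisfy $\mathbb E\prod f_i(g_i)\ge\prod\|f_i\|_\mu$ for $f_i\ge0$ [CDP]. Applied to the cones over the $A_i$, this gives $\mathbb EP_{\hat R}\ge\prod\sigma(A_i)^{1/\mu}$, where $\hat R=\operatorname{Gram}(g_i/|g_i|)\to R$ in probability.

The averaging operator at inner product $r$ has eigenvalues $\mathbb E(r+iU\sqrt{1-r^2})^d$, where $U$ is a coordinate of a uniform point on $S^{n-2}$ [GL]. These equal $r^d+o(1)$, uniformly in $d$ and $|r|\le r_0$. Changing one entry at a time, as in Section 2, gives $\mathbb E|P_{\hat R}-P_R|=o(1)$.

## 4. Proof of Theorem 4

**Conventions.** We rescale so that distances and balls refer to $\|x\|=|x|/\sqrt n$, with inner product $\langle x,y\rangle=x\cdot y/n$. Gradients and covariance matrices use the standard coordinates. Volume is normalized by $\operatorname{vol}(B_1)=1$. We write $H$, $I$ and $J$ for differential entropy, mutual information and Fisher information. Constants never depend on $n$.

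**Idea.** If the neighbourhoods of $A$ grow slowly, there is a random point within $\ell<1/\sqrt2$ of $A$ whose law is as flat as a ball of radius $\rho>\frac12+\ell$. Two stationary walks with this law, driven by opposite noise, drift apart to distance nearly $2\rho$. Points of $A$ sampled near the two walkers start at distance less than 1 and end at distance more than 1. We arrange that this distance is predictable and changes in small steps. It must then pass near 1, which the next lemma rules out.

The lemma is a Fourier-decay estimate of a classical kind (cf. [MS]).

**Lemma 10.** There is an absolute constant $C$ such that, for large $n$, every $\eta\le1/2$, and every compact $A$ avoiding distance 1,
$$\operatorname{vol}^{\otimes2}\{(x,x')\in A^2:\ |\,\|x-x'\|-1|\le\eta\}\le(C\eta)^{n/4}\operatorname{vol}(A).$$

*Proof.* Let $F(t)$ be the average of $\operatorname{vol}(A\cap(A+tu))$ over unit vectors $u$. By Plancherel's theorem,
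$$F(t)=\int_0^\infty\!\!\int_{-1}^1e^{itrw}g(w)\,dw\,d\mu(r),\qquad g(w)=c_n(1-w^2)^{(n-3)/2},$$
where $c_n\le n$ and $\mu$ is a positive measure of mass $\operatorname{vol}(A)$.

For $j\le(n-3)/2$, integration by parts shows that the $j$-th $t$-derivative of the inner integral is $(-t)^{-j}\int e^{itrw}(w^jg)^{(j)}dw$. Leibniz's rule gives $|(w^jg)^{(j)}|\le n2^n(3n)^j$. Hence $F$ is $C^j$ on $[1/2,3/2]$, and there
$$|F^{(j)}|\le2n2^n(6n)^j\operatorname{vol}(A).$$

Since $A$ is compact, $F$ vanishes near 1. Taylor's theorem with $j=\lceil n/4\rceil$ gives $F(t)\le2n2^n(24e\eta)^j\operatorname{vol}(A)$ for $|t-1|\le\eta$. Integrate against $nt^{n-1}dt$. ∎

Suppose now that, for infinitely many $n$, there is a compact $A$ avoiding distance 1 with $\operatorname{vol}(A+B_L)<\lambda^n\operatorname{vol}(A)$. We work along these $n$.

### Step 1. A flat distribution near $A$

*Along a subsequence, there are constants $\ell<1/\sqrt2$, $\rho>\frac12+\ell$ and $K$, and random pairs $(X,Z)$, such that:*

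(a) $X\in A$ and $\|X-Z\|\le\ell$;

(b) $X$ has density at most $K^n/\operatorname{vol}(A)$, and its conditional density given $Z$ is at most $K^n$;

(c) $Z$ is bounded and $J(Z)\le n/\rho^2$.

Let $h=L/M_0$, with the integer $M_0$ so large that
$$\sum_{i=0}^{M_0-3}\frac h{\frac12+(i+5)h}>\log\lambda.\tag5$$
This is possible because the sum tends to $\log(1+2L)$.

The function $u(z)=h^{-n}\operatorname{vol}(A\cap(z+B_h))$ takes values in $[0,1]$, has integral $\operatorname{vol}(A)$, and vanishes outside $A+B_L$. So the compact set $E_0=\{u\ge\lambda^{-n}/2\}$ has volume at least $\operatorname{vol}(A)/2$.

Put $E_i=E_0+B_{ih}$. Then $E_{M_0-2}\subseteq A+B_L$, so $\operatorname{vol}(E_{M_0-2})\le2\lambda^n\operatorname{vol}(E_0)$. By (5), for large $n$ some $i\le M_0-3$ satisfies
$$\operatorname{vol}(E_{i+1})\le\exp\Big(\frac{nh}{\frac12+(i+5)h}\Big)\operatorname{vol}(E_i).\tag6$$
Pass to a subsequence on which $i$ is constant. Put $\ell=(i+2)h<L$, $\rho=\frac12+\ell+h$ and $\rho_1=\rho+h$.

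Let $Z$ have density proportional to $\psi^2$, where
$$\psi(z)=\big(e^{-n\operatorname{dist}(z,E_i)/(2\rho_1)}-e^{-nh/(2\rho_1)}\big)_+ .$$
Then $Z\in E_{i+1}$ and $\int\psi^2\ge\operatorname{vol}(E_i)/2$. Almost everywhere,
$$|\nabla\psi|\le\frac{\sqrt n}{2\rho_1}\big(\psi+e^{-nh/(2\rho_1)}1_{E_{i+1}}\big).$$
By (6), the second summand is negligible in $L^2$ compared with $\psi$. Thus
$$J(Z)=4\frac{\int|\nabla\psi|^2}{\int\psi^2}\le(1+o(1))\frac n{\rho_1^2},$$
which gives (c).

Given $Z$, let $X$ be uniform on $A\cap(Z+B_\ell)$. The ball $Z+B_\ell$ contains a ball of radius $h$ centred in $E_0$, so this set has volume at least $\frac12(h/\lambda)^n$. The density of $Z$ is at most $4/\operatorname{vol}(A)$. Properties (a) and (b) follow.

**Remaining constants.** Fix $D$ with $1+2\ell<D<2\rho$. Fix $0<\eta\le1/18$ with
$$K^2(9C\eta)^{1/4}\le1/e.\tag7$$
Let $N$ be a large constant integer, chosen in Step 4, and put $\tau=\eta^2/N$.

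### Step 2. Revealing a little information

Put $V=X-Z$ and $Z_s=Z+W_s$, where $W$ is an independent standard Brownian motion. With another independent standard Gaussian vector $G_0$, define
$$Y=\big(\lfloor n\|V\|^2\rfloor,\ \sqrt\gamma\,V+G_0\big).$$

We choose $\gamma$ by the stochastic localization argument of [E, EM]. It rests on the following identity: for any bounded random vector $V$ independent of $G_0$, the matrix $\Sigma_\gamma=\operatorname{Cov}(V\mid\sqrt\gamma V+G_0)$ satisfies
$$\frac d{d\gamma}\mathbb E\operatorname{tr}\Sigma_\gamma=-\mathbb E\operatorname{tr}(\Sigma_\gamma^2).$$
Applying it conditionally on $(Z_s,\lfloor n\|V\|^2\rfloor)$ gives
$$\int_0^\infty\mathbb E\operatorname{tr}\big(\operatorname{Cov}(V\mid Z_s,Y)^2\big)\,d\gamma\le\mathbb E|V|^2\le n.$$
So we can fix $\gamma\le n^{-1/2}$ such that
$$\mathbb E\operatorname{tr}\big(\operatorname{Cov}(V\mid Z_s,Y)^2\big)\le Nn^{3/2}\quad\text{for all }s\in\{\tau,2\tau,\dots,N\tau\}.\tag8$$
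The Gaussian channel bound gives
$$I(X,Z;Y)=I(V;Y)\le\log(n+1)+\gamma n/2=o(n).\tag9$$

Let $m_s=\mathbb E[V\mid Z_s,Y]$. By the Markov property,
$$\mathbb E\|m_s-m_{s+\tau}\|^2=\mathbb E\|m_s\|^2-\mathbb E\|m_{s+\tau}\|^2.$$
These differences telescope, so we can fix $s\in\{\tau,\dots,N\tau\}$ with
$$\mathbb E\|m_s-m_{s+\tau}\|^2\le1/N.\tag{10}$$

Let $\nu$ be the law of $(Z_s,Y)$. For a *state* $\omega=(z,y)$, define, conditionally on $(Z_s,Y)=\omega$,
$$m(\omega)=\mathbb E[V\mid\omega],\qquad w(\omega)=\mathbb E[\|V\|^2\mid\omega]-\|m(\omega)\|^2.$$
Then $\|m\|\le\ell$ and $0\le w\le\ell^2$. Note that $y$ determines $\|V\|^2$ to within $1/n$.

### Step 3. A stationary move

We add Gaussian noise and then resample backwards, as in the proximal sampler of [LST].

Let $\omega=(z,y)\sim\nu$, let $\xi$ be an independent standard Gaussian vector, and put $\omega^+=(z+\sqrt\tau\xi,y)$. De Bruijn's identity and (c) give $\frac d{dt}H(Z_t)=\frac12J(Z_t)\le\frac12J(Z)\le n/(2\rho^2)$. Together with (9), this yields
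$$\begin{aligned}I(\xi;\omega^+)&=H(Z_{s+\tau}\mid Y)-H(Z_s\mid Y)\\&\le H(Z_{s+\tau})-H(Z_s)+I(Z_s;Y)\le\frac{\tau n}{2\rho^2}+o(n).\end{aligned}$$

Talagrand's inequality [T] states that a law with relative entropy $\mathcal D$ with respect to the standard Gaussian measure is the image of that measure under a map (the Knothe map) with mean squared Euclidean displacement at most $2\mathcal D$. Let $\Theta(\omega^+,\cdot)$ be this map for the conditional law of $\xi$ given $\omega^+$. For a fresh standard Gaussian vector $\zeta$,
$$\mathbb E\|\Theta(\omega^+,\zeta)-\zeta\|^2\le\tau/\rho^2+o(1).$$

Define the proposed state $\tilde\omega=(\tilde z,y)$ by
$$\tilde z=z+\sqrt\tau\,\xi-\sqrt\tau\,\Theta(\omega^+,\zeta).$$
With $G=(\xi-\zeta)/\sqrt2$, we have
$$\tilde z-z=\sqrt{2\tau}\,G+e,\qquad(\mathbb E\|e\|^2)^{1/2}\le\tau/\rho+o(1).\tag{11}$$

Given $\omega^+$, the states $\omega$ and $\tilde\omega$ are independent and identically distributed. So the pair $(\omega,\tilde\omega)$ is exchangeable. Moreover $\mathbb E\|\tilde z-z\|^2\le4\tau$, and (10) gives $\mathbb E\|m(\tilde\omega)-m(\omega)\|^2\le2/N$.

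*Accept* the proposal if
$$\|\tilde z-z\|\le\eta^2\quad\text{and}\quad\|m(\tilde\omega)-m(\omega)\|\le\eta^2,$$
and otherwise stay at $\omega$. The rule is symmetric in $\omega$ and $\tilde\omega$, so the resulting move preserves $\nu$. By Markov's inequality, the rejection probability is at most
$$q=\frac{4\tau+2/N}{\eta^4},$$
which tends to zero as $N\to\infty$.

### Step 4. Opposite walks separate

Start two walks at $\omega_0=\omega'_0\sim\nu$. At each step draw fresh $(\xi,\zeta)$. Move the first walk using $(\xi,\zeta)$ and the second using $(-\xi,-\zeta)$. Each walk has law $\nu$ at all times.

Put $S_j=z_j-z'_j$ and $D_j=(\mathbb E\|S_j\|^2)^{1/2}$. Let $\iota,\iota'\in\{0,1\}$ indicate acceptance in the two walks. Then
$$S_{j+1}=S_j+(\iota+\iota')\sqrt{2\tau}\,G+\iota e-\iota'e'.$$

Suppose $D_j\le D$. Since $G$ is independent of $S_j$, we have $\mathbb E|\langle S_j,G\rangle|\le D/\sqrt n$. Also $\|G\|^2\to1$ in $L^1$, and $\Pr(\iota=\iota'=1)\ge1-2q$. Expanding the square gives
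$$\mathbb E\big\|S_j+(\iota+\iota')\sqrt{2\tau}\,G\big\|^2\ge D_j^2+8\tau(1-2q)-o(1).$$
By (11) and Minkowski's inequality,
$$\begin{aligned}D_{j+1}-D_j&\ge\sqrt{D_j^2+8\tau(1-2q)}-D_j-\frac{2\tau}\rho-o(1)\\&\ge\tau\Big(\frac{4(1-2q)}D-\frac2\rho-O(\tau)\Big)-o(1).\end{aligned}$$
Because $D<2\rho$, we can fix $N$ so large that the last expression is bounded below by a positive constant for large $n$.

Hence there is a constant $M$ such that $D_j>D$ for some $j\le M$. The acceptance rule gives $\|S_j\|\le2\eta^2M$ always. Since $D>1+2\ell$, the event $\|S_j\|>1+2\ell$ has probability bounded away from zero.

Define the *predicted distance* between two states by
$$d(\omega,\omega')=\big(\|z+m(\omega)-z'-m(\omega')\|^2+w(\omega)+w(\omega')\big)^{1/2}.$$
It has three properties along the walks.

- At time 0, $d\le\sqrt2\,\ell<1$.
- When $\|S_j\|>1+2\ell$, we have $d>1$.
- In one step, $d$ changes by at most $6\eta$. Indeed, the vector inside the norm moves by at most $4\eta^2$. Since $y$ never changes, each $w$ changes by at most $2\ell\eta^2+1/n\le2\eta^2$. So $d$ changes by at most $4\eta^2+2\eta$.

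Consequently there are a constant $c>0$ and a deterministic time $j_*\le M$ such that $(\omega,\omega')=(\omega_{j_*},\omega'_{j_*})$ satisfies
$$\Pr\big(|d(\omega,\omega')-1|\le6\eta\big)\ge c.\tag{12}$$

### Step 5. The prediction is accurate

Given $(\omega,\omega')$, sample $(X,Z)$ and $(X',Z')$ independently from the conditional laws of the original pair, given $(Z_s,Y)=\omega$ and $(Z_s,Y)=\omega'$ respectively. Each of $(X,Z,\omega)$ and $(X',Z',\omega')$ has the original joint law of $(X,Z,(Z_s,Y))$.

Write $m=m(\omega)$, $V=X-Z$ and $U=V-m$, and similarly with primes. Let $v$ be any random vector with $\|v\|=O(1)$ that is conditionally independent of $U$ given $\omega$. By (8),
$$\mathbb E\langle U,v\rangle^2\le O(1/n)\,\mathbb E\|\operatorname{Cov}(V\mid\omega)\|_{\rm op}=O(n^{-1/4}).$$
Apply this with $v=m$, with $v=z+m-z'-m'$ and with $v=U'$, and symmetrically for $U'$. In probability,
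$$\|U\|^2=\|V\|^2-\|m\|^2-2\langle U,m\rangle=w(\omega)+o(1),$$
and therefore
$$\|(z+V)-(z'+V')\|=d(\omega,\omega')+o(1).$$

Finally, $\|X-(z+V)\|=\|Z-z\|=\sqrt s+o(1)\le\eta+o(1)$ in probability, and likewise for $X'$. By (12),
$$\Pr\big(|\,\|X-X'\|-1|\le9\eta\big)\ge c-o(1).\tag{13}$$

### Step 6. The contradiction

Given $(X,Z')$, let $X''$ be uniform on $A\cap(Z'+B_\ell)$. By (b), Lemma 10 and (7),
$$\Pr\big(|\,\|X-X''\|-1|\le9\eta\big)\le K^{2n}(9C\eta)^{n/4}\le e^{-n}.$$

The relative entropy of the law of $(X,Z',X')$ with respect to that of $(X,Z',X'')$ is $I(X;X'\mid Z')$. Given $\omega'$, the point $X$ is independent of $(X',Z')$. Also, the noise $z'-Z'$ is independent of $(X',Z',y')$. So data processing and (9) give
$$I(X;X'\mid Z')\le I(\omega';X'\mid Z')=I(y';X'\mid Z')=o(n).$$

For probability measures $P,Q$ and an event $\mathcal A$, one has
$$P(\mathcal A)\log\frac1{Q(\mathcal A)}\le\mathrm{KL}(P\|Q)+\log2.$$
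Hence the probability in (13) is $o(1)$. This contradiction proves Theorem 4. ∎
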